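\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Generic Completeness on the Line]{Generic Completeness of the Regularised Collinear $n$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Binary collisions in the collinear $n$-body problem can be regularised, even when several occur at once. The resulting flow is still incomplete. A solution may end in a collision of three or more bodies or, as Mather and McGehee discovered, become unbounded in finite time. It is proved that, for every $n$ and for an open set of masses of full measure, a residual set of initial conditions gives solutions defined for all time. The proof has two parts. First, symplectic rigidity forces any open set of singular solutions to contain a multiple collision. Second, every multiple collision orbit is shown to be a limit of solutions that break up into one binary and $n-2$ single bodies. The same construction yields solutions that become unbounded in finite time for every $n\geq4$.
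\end{abstract}
\maketitle

\section{Introduction}

Bodies confined to a line cannot avoid one another, so the collinear $n$-body problem has no long-term dynamics until its collisions are regularised. For binary collisions this is well understood. An isolated one is removed by the Levi-Civita transformation. Solutions also pass continuously through simultaneous binary collisions \cite{SL,ElB}. For four bodies the passage is exactly $C^{8/3}$, a result of Mart\'inez and Sim\'o \cite{MS} that was explained geometrically by Duignan and Dullin \cite{DD}. These results are local. Their purpose is to produce a flow that can be followed indefinitely, and this paper asks whether they do so.

Let $q_1\leq\dots\leq q_n$ be the positions of bodies with masses $m_1,\dots,m_n>0$. Continue each solution through all of its binary collisions, simultaneous or not. Two kinds of singularity remain. At a \emph{multiple collision}, three or more bodies converge to one point. At a \emph{non-collision singularity}, the diameter $q_n-q_1$ tends to infinity in finite time. McGehee \cite{McG} showed that the first kind cannot in general be regularised, and the second kind does occur.

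\begin{thm}[Mather and McGehee \cite{MM} (1975)]
For suitable masses, the regularised collinear $4$-body problem has non-collision singularities.
\end{thm}

The most one can hope for is therefore that singular solutions are exceptional.

\begin{definition}
The regularised flow is \emph{generically complete} if the initial conditions whose solutions exist for all $t\in\R$ form a dense $G_\delta$ subset of phase space.
\end{definition}

In dimension at least two the corresponding question has a long history. Saari proved that collision orbits have measure zero and are of first category \cite{Sa1,Sa2}. Broader versions of the measure statement are due to Fleischer and Knauf \cite{FK}, who also consider multiple collisions on the line, and to Duignan and Quaschner \cite{DQ}. Non-collision singularities were constructed by Xia \cite{Xia} and Xue \cite{Xue}. They have measure zero for four bodies \cite{Sa3}. The same statement for all $n$ heads Simon's list of problems \cite{Simon}, and the recent work of Quaschner \cite{Qua} reaches systems whose unbounded subsystems have four bodies each. These arguments use the fact that a body travelling between distant clusters has to be aimed with great precision. On the line it cannot miss. We know of no earlier result showing that the non-collision singularities of the regularised collinear problem are exceptional, even for $n=4$.

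Say that a solution \emph{disintegrates} if it exists for all $t\geq0$, one pair of neighbours stays at bounded distance, and the centre of mass of this pair and the other $n-2$ bodies have distinct limiting velocities. The main result is the following.

\begin{thm}\label{thm:main}
For each $n\geq3$ there is an open set $\MM_n\subset(0,\infty)^n$ of full measure such that, for masses in $\MM_n$:
\begin{enumerate}[(i)]
\item For every $T>0$, the initial conditions whose solutions fail to exist on $[-T,T]$ form a closed nowhere dense set. In particular, the regularised collinear $n$-body flow is generically complete.
\item Every initial condition leading to a multiple collision is a limit of initial conditions whose solutions disintegrate, with arbitrarily large limiting speeds.
\end{enumerate}
\end{thm}

Both kinds of singularity occur for masses in $\MM_n$.

\begin{thm}\label{thm:exist}
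For each $n\geq4$ there is a non-empty open subset of $\MM_n$ for which the regularised collinear $n$-body problem has non-collision singularities.
\end{thm}

Section \ref{sec:coords} introduces the regularised flow and a measure of the size of the system that is nearly convex in time. Section \ref{sec:squeeze} uses it to show that a ball of non-collision singular solutions would be carried into a symplectically thin set. This contradicts Hofer's energy--capacity inequality, so any open set of singular solutions contains a multiple collision.

Multiple collisions cannot simply be discarded, because triple collision has codimension one and might occur densely. Theorem \ref{thm:main}(ii) removes this possibility. The difficulty in proving it is that a near triple collision creates a tight binary, and each later encounter with this binary may release more energy. Section \ref{sec:three} shows that the phase of the binary can be chosen so that an encounter is almost elastic. In Section \ref{sec:global} this choice is made at every encounter. The system then moves like a set of elastic point masses, which collide only finitely often.

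\section{Coordinates and Singularities on the Line}\label{sec:coords}

\subsection{Regularised Solutions}
Let $\CC=\{q\in\R^n: q_1\leq\dots\leq q_n\}$. The Hamiltonian on $\PP=\operatorname{int}\CC\times\R^n$ is
\[
H=K-U,\qquad K=\sum_i\frac{p_i^2}{2m_i},\qquad U=\sum_{i<k}\frac{m_im_k}{q_k-q_i}.
\]
The \emph{gaps} are $g_j=q_{j+1}-q_j$, and $g_{\min}$ is the least of them. Adding the vector $\mathbf d=(1,2,\dots,n)$ to $q$ increases every gap by one. \emph{Pair $j$} consists of bodies $j,j+1$, and \emph{triple $j$} of bodies $j,j+1,j+2$. To \emph{rescale by $\Lambda$} is to replace a solution $q(t)$ by the solution $\Lambda q(\Lambda^{-3/2}t)$. The letters $c,C$ denote positive constants that may change from line to line.

For pair $j$ put $\kappa_j=m_j+m_{j+1}$ and
\begin{equation}\label{eq:pair}
\sigma_j=g_j\dot g_j,\qquad h_j=\tfrac12\dot g_j^2-\kappa_j/g_j,\qquad\text{so that}\quad \sigma_j^2=2h_jg_j^2+2\kappa_jg_j.
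\end{equation}
If the neighbouring gaps are at least $d$, the other bodies contribute a smooth tidal term $f_j$ with $|f_j|\leq Cg_j/d^3$, and
\begin{equation}\label{eq:tidal}
\ddot g_j=-\frac{\kappa_j}{g_j^2}+f_j,\qquad \dot h_j=f_j\dot g_j,\qquad \frac{d^2}{dt^2}g_j^2=4h_j+\frac{2\kappa_j}{g_j}+2g_jf_j.
\end{equation}

Consider a configuration at which the gaps $g_j$, $j\in J$, vanish, no two of them adjacent. Near it, a \emph{state} is described by $(g_j,\sigma_j,h_j)$ for $j\in J$, subject to \eqref{eq:pair} and $g_j\geq0$, together with the \emph{outer variables}. These are the positions and velocities of the centres of mass of those pairs and of the remaining bodies. A \emph{regularised solution} is a continuous curve of states that has isolated collision times and solves Newton's equations at all other times. This is the usual continuation, in which the energy of each binary is preserved \cite{ElB,DD}. From now on it is simply called a solution.

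We also use the \emph{softened} problem, in which each $1/r$ in $U$ is replaced by $1/r-\varepsilon/r^2$. The softened $U$ is bounded above and tends to $-\infty$ at collisions. Its flow $\phi^\varepsilon_t$ on $\PP$ is therefore smooth, symplectic and complete. The continuity of the regularised flow is known \cite{SL,ElB}, but we need the following stronger form.

\begin{lemma}\label{lem:flow}
Each state lies on a unique maximal solution. On compact subintervals of its domain:
\begin{enumerate}[(i)]
\item It is the uniform limit of any solutions whose initial states converge to its own. This remains true if they are subject to external acceleration fields that tend to zero together with their spatial derivatives. Each of its binary collisions is the limit of exactly one collision of the same pair.
\item If its initial state is $x\in\PP$, its positions are the uniform limit of those of $\phi_t^\varepsilon(x')$ as $(x',\varepsilon)\to(x,0)$.
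\end{enumerate}
\end{lemma}
\begin{proof}
In the softened case add $\kappa_j\varepsilon/g_j^2$ to $h_j$. The last two identities in \eqref{eq:tidal} are unchanged, and $\dot g_j^2\leq2h_j+2\kappa_j/g_j$. In all cases, then, there is a short time interval, uniform near a given state, on which $h_j$, $g_j^{3/2}$ and the outer variables are uniformly Lipschitz and $(g_j^2)''\geq1$. A subsequence converges by the Arzel\`a--Ascoli theorem. In the limit each $g_j$ has at most one zero, Newton's equations hold elsewhere, and $|\sigma_j|\leq C\sqrt{g_j}$. So the limit is a solution. This proves existence, and convergence will follow from uniqueness. Without softening, $\sigma_j$ is strictly increasing while $g_j$ is small, and by \eqref{eq:pair} it vanishes there only with $g_j$. This gives the statement on collisions.

For uniqueness, take two solutions with the same state at $t=0$, when the pairs $j\in J$ collide. For small $t>0$ both satisfy $\dot g_j=(2h_j+2\kappa_j/g_j)^{1/2}$ and $g_j\asymp t^{2/3}$. Write $\delta$ for the difference between the two solutions, and let $D(t)$ be the largest difference of the $h_j$ and the outer variables on $[0,t]$. The formula for $\dot g_j$ is decreasing in $g_j$, so $\frac{d}{dt}|\delta g_j|\leq Ct^{1/3}D$. Hence
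\[
|\delta g_j|\leq Ct^{4/3}D,\qquad|\delta\dot g_j|\leq Ct^{1/3}D,\qquad|\delta\dot h_j|\leq Ct^{-1/3}D.
\]
The derivatives of the outer variables differ by at most $CD$. Thus $D(t)\leq Ct^{2/3}D(t)$, and $D=0$ for small $t$.
\end{proof}

The forward existence time $T^+(x)$ is consequently lower semicontinuous, and the sets $\{T^+\leq T\}$ are closed.

\subsection{A Nearly Convex Measure of Size}
We need a convex function of $q$ that does not feel the forces between nearby bodies. Such functions are familiar in scattering theory from the work of Graf and Yafaev; see \cite{DG}. On the line there is a simple one. Let $\bar q$ be the centre of mass. For $z\in\operatorname{int}\CC$ put
\[
\Pi_j(q)=\sum_{i>j}m_i(q_i-\bar q),\qquad F_z(q)=\max_{1\leq j<n}\frac{\Pi_j(q)}{\Pi_j(z)}.
\]
Each $F_z$ is Lipschitz and is comparable on $\CC$ to the diameter.

\begin{lemma}\label{lem:convex}
There is a constant $C_z$ such that, along any regularised or softened solution, $F_z+C_za^{-2}t^2$ is convex on every time interval on which $F_z\geq a>0$.
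\end{lemma}
\begin{proof}
We have $\Pi_0=\Pi_n=0$ and
\[
g_j=\frac{\Pi_j-\Pi_{j-1}}{m_j}+\frac{\Pi_j-\Pi_{j+1}}{m_{j+1}}.
\]
Suppose the maximum is attained at $j$. At the vector $q-F_z(q)z$ we have $\Pi_j=0$ and $\Pi_{j\pm1}\leq0$. Hence $g_j(q)\geq F_z(q)g_j(z)$. Only forces across this gap contribute to $\ddot\Pi_j$, and the softening is repulsive. So $\Pi_j$ is $C^2$ near the time in question, with $\ddot\Pi_j\geq-C/g_j^2$. Thus $F_z$ is touched from below, at each time, by a $C^2$ function with second derivative at least $-2C_za^{-2}$.
\end{proof}

This gives von Zeipel's theorem for the regularised flow.

\begin{corollary}\label{cor:zeipel}
If $T^+<\infty$, the solution ends in a multiple collision or in a non-collision singularity.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:convex}, $F_z$ cannot rise from $a$ to $a'>a$ and return to $a$ in arbitrarily short times. So it has a limit in $[0,\infty]$ as $t\to T^+$. Suppose these limits are finite, and let $q',q''$ be limit points of $q(t)$. For $z=q'+\eta\mathbf d$ with $\eta>0$ we have $F_z(q'')=F_z(q')\leq1$. Letting $\eta\to0$ gives $\Pi_j(q'')\leq\Pi_j(q')$ for all $j$. By symmetry $q'=q''$, so $q(t)$ converges. If the limit had only binary collisions, then $|\dot h_j|\leq C(1+|h_j|)^{1/2}$ for the colliding pairs. The state would converge and the solution would continue.
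\end{proof}

\subsection{The Approach to a Multiple Collision}
The next lemma adapts the classical estimates of Sundman and Sperling \cite{Sp} to regularised solutions.

\begin{lemma}\label{lem:isolated}
A solution that ends in a multiple collision at time $T$ has no binary collisions in some interval $(T-\delta,T)$, and its action there is finite.
\end{lemma}
\begin{proof}
Group the bodies into clusters according to their limiting positions. Let $\rho^2$, $K_0$ and $U_0$ be the sums over the clusters of the internal moments of inertia, kinetic energies and potentials. The cluster centres have bounded accelerations, so $K_0-U_0$ is bounded. The function $\rho^2$ is $C^1$ through binary collisions, and
\begin{equation}\label{eq:LJ}
(\rho^2)''=4K_0-2U_0+O(\rho)=2U_0+O(1).
\end{equation}
Hence $\rho^2$ is convex near $T$ and decreases to zero. The function $S=\rho\dot\rho^2$ satisfies
\[
\dot S=\dot\rho\,\bigl(2K_0-\dot\rho^2+O(1)\bigr)\leq C|\dot\rho|,
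\]
so it has a finite limit. Integrating gives $(\rho^2)'=-(a+o(1))s^{1/3}$ for some $a\geq0$, where $s=T-t$. For fixed $\eta\in(0,1)$, equation \eqref{eq:LJ} now gives
\[
\int_t^{t+\eta s}U_0\leq(a\eta+o(1))s^{1/3}.
\]
On the other hand $K\leq C/g_{\min}$, so $g_{\min}^{3/2}$ is Lipschitz. A collision at time $t$ therefore makes the integral at least $c(\eta s)^{1/3}$. For small $\eta$ this is impossible when $t$ is close to $T$. Finiteness of the action also follows from \eqref{eq:LJ}.
\end{proof}

\section{Open Sets of Singular Solutions}\label{sec:squeeze}

At bounded energy, a gap of size $\delta$ permits momenta of size $\delta^{-1/2}$. The product of the two tends to zero with $\delta$, so states of large kinetic energy form a symplectically thin set. Symplectic rigidity keeps a ball out of such a set. Kuksin \cite{Kuk} used the same principle to limit the transfer of energy to high frequencies in Hamiltonian PDEs.

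\begin{thm}[Hofer \cite{Hof}; see also \cite{LM}]\label{thm:hofer}
Let $X\subset\R^{2n}$ be a symplectically embedded closed ball of radius $r$. If the time-one map of a smooth compactly supported Hamiltonian $G$ moves $X$ off itself, then $\pi r^2\leq\max G-\min G$.
\end{thm}

\begin{proposition}\label{prop:squeeze}
Let the masses be arbitrary. If $T^+\leq T<\infty$ on a closed ball $\Ball\subset\PP$, then some solution starting in $\Ball$ ends in a multiple collision.
\end{proposition}
\begin{proof}
Suppose not, and let $F=F_{\mathbf d}$. Choose $a>\max_\Ball F$ and a large number $R$. By Corollary \ref{cor:zeipel}, every solution from $\Ball$ has $F>R$ at some time before $T$. By Lemma \ref{lem:flow}(ii) and compactness, the same holds for the softened flow with some $\varepsilon\in(0,1)$.

Apply Lemma \ref{lem:convex} from the last time at which $F=a$ before $F$ exceeds $R$. From the time it exceeds $R$ until time $T$, the slope of $F$ is at least $(R-a)/T-CT>0$. Hence the minimum of $K$ on $X=\phi_T^\varepsilon(\Ball)$ tends to infinity with $R$. The energy on $X$ is bounded independently of $R$ and $\varepsilon$, and $K\leq C+C/g_{\min}$. Given $\delta\in(0,1)$, we can therefore choose $R$ so that
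\begin{equation}\label{eq:thin}
g_{\min}\leq\delta,\qquad|p\cdot\mathbf d|\leq C_1g_{\min}^{-1/2}\qquad\text{on }X,
\end{equation}
where $C_1$ does not depend on $\delta$.

Let $\chi$ be smooth and non-decreasing on $(0,\infty)$, with $\chi(g)=6C_1\sqrt g$ for $g\leq\delta$ and $\chi\leq12C_1\sqrt\delta$ everywhere. The time-one map of $G=\sum_j\chi(g_j)$ is $(q,p)\mapsto(q,p-\nabla G)$. On $X$,
\[
\nabla G\cdot\mathbf d=\sum_j\chi'(g_j)\geq3C_1g_{\min}^{-1/2}.
\]
So every point of the image of $X$ violates \eqref{eq:thin}. The set swept out by $X$ is compact in $\PP$, and $G$ may be cut off outside a neighbourhood of it. Theorem \ref{thm:hofer} gives $\pi r^2\leq12nC_1\sqrt\delta$, where $r$ is the radius of $\Ball$. This fails for small $\delta$.
\end{proof}

\section{Scattering of a Binary by a Third Body}\label{sec:three}

In this section $n=3$ and the centre of mass is at rest. The aim is Proposition \ref{prop:scatter}, which describes the outcomes of an encounter as the phase of the binary varies.

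\subsection{Escape}
Call the pairs $(1,2)$ and $(2,3)$, and their collisions, $A$ and $B$. Let $y$ be the distance from the centre of mass of $A$ to body $3$, and write $h=h_1$. With $\mu,\mu_1$ the reduced masses belonging to $y$ and $g_1$, the energy is
\[
e=\tfrac12\mu\dot y^2+\mu_1h-\frac{m_1m_3}{g_1+g_2}-\frac{m_2m_3}{g_2}.
\]
The function $y$ is comparable to the diameter and is $C^2$ through $A$-collisions. Moreover
\begin{equation}\label{eq:concave}
\ddot y\leq-c/y^2\qquad\text{away from $B$-collisions.}
\end{equation}
There are no non-collision singularities. Indeed, at one of them Lemma \ref{lem:convex} would give $K\to\infty$. One fixed gap, say $g_1$, would then be small and the other large, and $\ddot y$ would be bounded.

A solution \emph{escapes with $A$ bound} if it exists for all $t\geq0$, has finitely many $B$-collisions, and $\dot y$ and $h$ have limits $u'>0$ and $h'<0$. Call $u'$ its \emph{escape speed}. Its \emph{core} is the sequence of its collisions from the first $B$ to the last. Escape with $B$ bound is the mirror image.

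While $h$ stays below a negative constant and $y$ is large, $g_1$ is bounded and
\begin{equation}\label{eq:far}
|\ddot y|\leq Cy^{-2},\qquad|\dot h|\leq Cy^{-3}.
\end{equation}
If also $\dot y\geq c$ at some time when $y$ is large enough, these bounds persist, and $\dot y$ and $h$ change by only $O(1/y)$ afterwards. It follows that escape is an open condition. Among escaping states with $g_2>0$, the speed $u'$ is continuous and the core is locally constant.

\subsection{Study of the Triple Collision Manifold}
In the mass metric the configuration space is a wedge with polar coordinates $\rho\geq0$ and $0\leq\theta\leq\alpha$. The wall $\theta=0$ is $A$. Write $U=W(\theta)/\rho$. The function $W$ has $W''>0$ and simple poles at both walls. Let $\theta_c$ be its minimum point, and put $v_c=\sqrt{2W(\theta_c)}$. McGehee's variables $v=\rho^{1/2}\dot\rho$ and $w=\rho^{3/2}\dot\theta$, with ${}'=\rho^{3/2}d/dt$, satisfy
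\begin{gather*}
\rho'=\rho v,\qquad\theta'=w,\qquad v'=\tfrac12v^2+w^2-W,\qquad w'=-\tfrac12vw+W_\theta,\\
v^2+w^2=2W+2\rho e.
\end{gather*}

We use the following results of McGehee \cite{McG}. The regularised solutions of zero energy, taken modulo scaling, form a flow on a surface, the \emph{collision manifold}. On it $v$ is proper, and is strictly increasing along every orbit other than the two equilibria $c^\pm$, where $(\theta,v,w)=(\theta_c,\pm v_c,0)$. A solution of any energy ends in triple collision exactly when $(\theta,v,w)\to c^-$. The equilibrium $c^-$ is hyperbolic, and its unstable manifold is a curve in the collision manifold.

The two halves of this curve are called the \emph{branches}. The branch $\Gamma_A$ leaves towards the wall $A$, and $\Gamma_B$ towards $B$. Each represents a solution of zero energy, defined for all time.

\begin{lemma}\label{lem:horn}
If a solution of zero energy has $v>v_c$ and $\theta<\theta_c$ at some time, then it has no later $B$-collision and escapes with $A$ bound.
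\end{lemma}
\begin{proof}
We have $v\to\infty$ and $v^2\leq2W$. So $\theta$ never returns to $\theta_c$, and $g_1/y\to0$. By \eqref{eq:concave}, $y\to\infty$ and $\dot y$ decreases to some $u'\geq0$. If $u'=0$, then $\ddot y\geq-Cy^{-2}$ gives $\dot y\leq Cy^{-1/2}$. Since also $|\sigma_1|\leq C\sqrt{g_1}$, the quantity $v=\rho^{-1/2}(\mu y\dot y+\mu_1\sigma_1)$ would be bounded. Hence $u'>0$, and $h'<0$ by conservation of energy.
\end{proof}

\begin{definition}
A triple of masses is \emph{non-degenerate} if neither branch converges to $c^+$. Both branches then escape. The triple \emph{produces} a pair if one of its branches escapes with that pair bound.
\end{definition}

The degenerate masses were studied by Sim\'o \cite{Simo} in his search for regularisable triple collisions.

\begin{proposition}\label{prop:branches}
The non-degenerate triples form an open set of full measure. It contains $(1,\eta,1)$ for all but countably many $\eta$, and the pairs produced are locally constant on it. For a non-degenerate triple:
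\begin{enumerate}[(i)]
\item The collisions of $\Gamma_A$ begin with $AB$, and those of $\Gamma_B$ begin with $B$.
\item If both branches escape with $A$ bound, they have different numbers of $B$-collisions.
\end{enumerate}
\end{proposition}
\begin{proof}
In the strip $|v|<v_c$ of the collision manifold $w\neq0$, so $\theta$ runs from wall to wall. Unfold this motion by putting $\theta=\alpha\sin^2(\varphi/2)$ with $\varphi$ increasing. The $A$-collisions lie at $\varphi\in2\pi\Z$ and the $B$-collisions at $\varphi\in\pi+2\pi\Z$. The orbits satisfy
\begin{equation}\label{eq:strip}
\frac{dv}{d\varphi}=\frac\alpha4\sqrt{(2W-v^2)\sin^2\varphi},
\end{equation}
whose right side is positive and analytic. Let $\varphi_c\in(0,\pi)$ correspond to $\theta_c$. The branches $\Gamma_A$ and $\Gamma_B$ start at $\varphi=-\varphi_c$ and $\varphi=\varphi_c$. They cross $v=0$ at points $\varphi_A<\varphi_B$, which depend analytically on the masses because the unstable manifold does.

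Equation \eqref{eq:strip} is invariant under $(\varphi,v)\mapsto(2\pi k-\varphi,-v)$. So the orbits converging to $c^+$ cross $v=0$ at the points $2\pi k-\varphi_A$ and $2\pi k-\varphi_B$. Non-degeneracy therefore means that
\[
2\varphi_A,\quad2\varphi_B,\quad\varphi_A+\varphi_B\quad\text{do not belong to }2\pi\Z.
\]
For the masses $(1,\eta,1)$ with $\eta\to0$ we have $\cos\alpha=1/(1+\eta)$, so $\alpha\asymp\eta^{1/2}$, and
\[
W=\eta\sqrt{\mu_1}\Bigl(\frac1{\sin\theta}+\frac1{\sin(\alpha-\theta)}\Bigr)+\frac{\sqrt{\mu_1}}{\sin\theta+\sin(\alpha-\theta)},\qquad\mu_1=\frac\eta{1+\eta}.
\]
Thus $v_c\geq c$, while $W\sin^2\varphi$ is bounded. The right side of \eqref{eq:strip} is $O(\eta^{1/2})$, so $\varphi_A,\varphi_B\to\infty$. The three analytic functions above are therefore non-constant, even on this family. This proves the claims on the size of the non-degenerate set.

A branch reaches $v=v_c$ with $|\varphi-2\pi k|<\varphi_c$ exactly when it crosses $v=0$ in
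\[
I_k=(2\pi k-\varphi_B,\ 2\pi k-\varphi_A).
\]
By Lemma \ref{lem:horn} and its mirror image, this is the condition for it to escape with $A$ bound after exactly $k$ collisions of type $B$. Local constancy follows. The open interval $I_k$ has length $\varphi_B-\varphi_A$, so it cannot contain both $\varphi_A$ and $\varphi_B$. This proves (ii).

Finally, $k=0$ is impossible, since $y$ would be positive and strictly concave on all of $\R$. So $\Gamma_A$ passes $\varphi=0$ and $\varphi=\varphi_c$ inside the strip. Once a branch is beyond $\varphi_c$ its next collision is $B$, whether or not it leaves the strip first. This proves (i).
\end{proof}

For the rest of the section the triple is non-degenerate.

\begin{lemma}\label{lem:near}
Let the solution of a state $\xi$ end in triple collision. The solution of a nearby state repeats the finitely many binary collisions of $\xi$. It then either ends in triple collision with no further collision, or \emph{follows a branch}: after rescaling it is close to that branch, has the same collisions, and escapes with the same pair bound. In the second case the escape speed tends to infinity as the state tends to $\xi$.
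\end{lemma}
\begin{proof}
The nearby solution enters a small neighbourhood of $c^-$, in which there are no binary collisions. By hyperbolicity it either converges to $c^-$, or leaves close to a branch with $\rho$ small. Rescale it to $\rho=1$ at the exit and use the openness of escape. Undoing the rescaling multiplies speeds by $\rho^{-1/2}$, which tends to infinity.
\end{proof}

\subsection{Varying the Phase}
Fix a compact set $\Sigma$ of states with $e<0$, $\dot y<0$ and $g_2>0$. By \eqref{eq:concave}, each of their solutions reaches a $B$-collision or a triple collision.

A \emph{counter} on an arc $\xi(s)$ in $\Sigma$ is an integer function $\ell(s)$ that behaves like the number of $A$-collisions that have already occurred. That is, it is locally constant where $g_1>0$. Near a point $s_0$ with $g_1=0$, it equals $\ell(s_0)$ where $\sigma_1\geq0$ and $\ell(s_0)-1$ where $\sigma_1<0$. The arc \emph{makes $\max\ell-\min\ell$ turns}. Arcs that wind through all phases of a binary were already used in \cite{MM} to find triple collisions. Here they are also used to prescribe the escape speed.

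\begin{proposition}\label{prop:scatter}
There is a number $k_0$, depending on $\Sigma$, with the following properties.
\begin{enumerate}[(i)]
\item Suppose the triple produces $A$, and let $0<u_-<u_+$. There is a compact set $\mathcal G\subset\Sigma$ of states escaping with $A$ bound such that every arc making at least $k_0$ turns has a subarc in $\mathcal G$ on which the range of $u'$ is $[u_-,u_+]$.
\item There is a compact set $\mathcal K\subset\Sigma$ of states having a $B$-collision before any triple collision, such that every arc making at least $k_0$ turns meets $\mathcal K$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a subarc joining the two branches.}
Let $N(s)$ be $\ell(s)$ plus the number of $A$-collisions at positive times before the first $B$-collision or triple collision. Add $\frac12$ if the triple collision comes first. By Lemma \ref{lem:flow}, $N$ is constant near each point where it is an integer. Near any other point $s_0$, Lemma \ref{lem:near} and Proposition \ref{prop:branches}(i) leave three possibilities:
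\begin{itemize}
\item the solution ends in triple collision and $N=N(s_0)$;
\item it follows $\Gamma_A$ and $N=N(s_0)+\frac12$;
\item it follows $\Gamma_B$ and $N=N(s_0)-\frac12$.
\end{itemize}
For the same reasons $N-\ell$ is a locally bounded function of the state, and so is bounded on $\Sigma$.

If $k_0$ is large, there is thus an integer $m$ for which the disjoint closed sets $\{N\leq m-\frac12\}$ and $\{N\geq m+\frac12\}$ are both non-empty. Choose $s_A$ in the first and $s_B$ in the second at minimal distance. Then $N=m$ on the open interval $I$ between them. Every solution from $I$ has a $B$-collision. The two end solutions reach triple collision without one. The solutions from $I$ follow $\Gamma_A$ near $s_A$ and $\Gamma_B$ near $s_B$.

\emph{Step 2: how escape can fail.}
Among the branches that escape with $A$ bound, let $\Gamma$ be the one with fewest $B$-collisions. It is unique by Proposition \ref{prop:branches}(ii). Let $\mathcal O$ be the relatively open set of states in $\Sigma$ that escape with $A$ bound and have the same core as $\Gamma$. Suppose that $\xi_\nu\in\mathcal O$ converge to $\xi\notin\mathcal O$. There are two cases.

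(a) \emph{The solution of $\xi$ ends in triple collision.} Then $u'(\xi_\nu)\to\infty$, and $\xi_\nu$ follows a branch that escapes with $A$ bound. Its $B$-collisions are those of $\xi$ together with those of that branch. By the choice of $\Gamma$, the branch is $\Gamma$ and $\xi$ has no $B$-collision.

(b) \emph{The solution of $\xi$ exists for all $t\geq0$.} It has at least one $B$-collision, and no more than $\Gamma$ has. After the last one, \eqref{eq:concave} shows that $y\to\infty$ and that $\dot y$ decreases to a limit $u_\infty\geq0$. As $e<0$, one gap stays bounded. By \eqref{eq:tidal} its acceleration is eventually at most $-c$, so it closes infinitely often. Hence it is $g_1$, and the collisions of $\xi$ end in an infinite run of $A$'s.

The core of $\xi_\nu$ is a fixed finite sequence. For large $\nu$ it must therefore equal the core of $\xi$, and $\xi_\nu$ has no $B$-collisions beyond those inherited from $\xi$. Since $\xi\notin\mathcal O$, we get $u_\infty=0$. For each large $t$, concavity gives $u'(\xi_\nu)\leq\dot y_\nu(t)\to\dot y(t)$. Thus $u'(\xi_\nu)\to0$.

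\emph{Step 3: proof of (i).}
By Step 2, the set $\mathcal G=\{\xi\in\mathcal O:u_-\leq u'\leq u_+\}$ is compact. Start at the end of $I$ belonging to $\Gamma$. The arc begins in $\mathcal O$, with $u'$ arbitrarily large. Follow it until it first leaves $\mathcal O$, which happens at the other end at the latest. Case (a) cannot occur inside $I$, where there is a $B$-collision. Nor can it occur at the other end, where the other branch is followed. So case (b) occurs and $u'\to0$. The intermediate value theorem gives the subarc.

\emph{Step 4: proof of (ii).}
Let $Y$ be the value of $\rho$ at the first $B$-collision, with $Y=0$ if triple collision comes first. By Lemma \ref{lem:near}, $Y$ is continuous on $\Sigma$. A $B$-collision on the collision manifold is determined by its value of $v$. So the values $v_A,v_B$ of $v$ at the first $B$-collisions of the two branches are distinct. By compactness there is a $\delta>0$ such that, whenever $0<Y<\delta$, the value of $v$ at the first $B$-collision lies within $|v_A-v_B|/3$ of one of them. Along $I$ this value passes continuously from $v_A$ to $v_B$. Hence the arc meets $\mathcal K=\{Y\geq\delta\}$.
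\end{proof}

\section{Global Solutions Near a Multiple Collision}\label{sec:global}

\subsection{Geometric Sketch of Proof}
We return to $n$ bodies. A multiple collision orbit is first perturbed so that three bodies narrowly miss a triple collision. They emit a tight binary and a single body at great speed. On this scale of speed the other bodies are at rest, and gravity matters only during close approaches. If every approach were elastic, the system would separate after finitely many of them.

Approaches of two single bodies are elastic in the limit. Those involving the binary are made almost elastic by Proposition \ref{prop:scatter}(i). The small remaining spread in escape speed is stretched by the next flight into many turns, so the choice can be repeated. The exception is an approach by a body with which the binary forms a triple that does not produce it. There we find a new triple collision, one place further along the line, and begin again.

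\subsection{Creating a Tight Binary}
On the line the action is convex, and this lets us move the end point of a collision orbit freely. Minimisers with a fixed ordering were shown to be free of collisions, for equal masses, in \cite{YZ}. A short proof for all masses is included.

\begin{lemma}\label{lem:min}
Let the solution $q$ of $x\in\PP$ end at time $T$ in a multiple collision $q^*$. There are a time $t_0<T$ and a continuous map $b\mapsto x_b\in\PP$, defined for $b\in\CC$ near $q^*$, with $x_{q^*}=x$, such that the solution of $x_b$ has no collision in $[t_0,T)$ and tends to $b$ at time $T$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:isolated}, choose $t_0>0$ so that $q$ has no collision in $[t_0,T)$. Consider $\mathcal A=\int_{t_0}^T(K+U)$ on $H^1$ paths in $\CC$ from $q(t_0)$ to $b$. It is strictly convex, coercive and weakly lower semicontinuous. On the path
\[
b+\Bigl(\frac{T-t}{T-t_0}\Bigr)^{2/3}(q(t_0)-b)
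\]
it is bounded, locally uniformly in $b$. So there is a unique minimiser $\gamma_b$.

Suppose $\gamma_b$ has a collision at $t_1\in(t_0,T)$. Take a smooth $\psi\geq0$ supported in $(t_0,T)$ with $\psi(t_1)>0$. By monotone convergence, the right derivative of $\mathcal A(\gamma_b+\lambda\psi\mathbf d)$ at $\lambda=0$ is at most $C-c\int\psi\,g_{\min}^{-2}$. This is $-\infty$, because $g_{\min}\leq C|t-t_1|^{1/2}$ on an $H^1$ path. Hence $\gamma_b$ solves Newton's equations without collision on $[t_0,T)$.

Next, $\gamma_{q^*}=q$. For a competitor $\gamma$, convexity and Newton's equations give
\[
\mathcal A_{[t_0,t]}(\gamma)-\mathcal A_{[t_0,t]}(q)\geq p(t)\cdot(\gamma(t)-q(t)).
\]
Here $|\gamma-q|\leq C(T-t)^{1/2}$, and $\liminf_{t\to T}(T-t)^{1/2}|p(t)|=0$ since $p\in L^2$.

The minimal action is a convex, locally bounded function of $b$ on a polyhedral cone, and so is upper semicontinuous. Together with weak lower semicontinuity and uniqueness, this shows that $\gamma_b$ depends continuously on $b$ in the uniform norm. By Newton's equations $\dot\gamma_b(t_0)$ is continuous too. Flow back to time $0$ to obtain $x_b$.
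\end{proof}

Suppose that triple $j$ takes part in the collision $q^*$. Choose $b_0$ near $q^*$ with $g_j=g_{j+1}=0$ and all other gaps positive. For large $\Lambda$, alter $b_0$ so that $(g_j,g_{j+1})=(0,1/\Lambda)$, keeping the other bodies and the centre of the triple fixed. Let $x(\Lambda)$ be the corresponding initial condition. Move the origin of time to $T$ and rescale the solution of $x(\Lambda)$ by $\Lambda$.

\begin{lemma}\label{lem:launch}
As $\Lambda\to\infty$, the rescaled internal state of the triple at time $0$ converges to the state of $\Gamma_A$ at its first collision, normalised by $g_{j+1}=1$. The rescaled velocities of its centre and of the other bodies tend to zero. The gaps $(1/\Lambda,0)$ give $\Gamma_B$ in the same way.
\end{lemma}
\begin{proof}
Before rescaling, the other bodies stay away from the triple and from each other on $[t_0,T]$, uniformly in $\Lambda$. So their velocities, the velocity of the centre of the triple and its internal energy are bounded. All of these tend to zero after rescaling, as does the external field acting on the triple.

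Use the notation of Section \ref{sec:three} for the triple. At time $0$ we have $\frac12\mu\dot y^2+\mu_1h=O(1)$. If $\dot y$ were unbounded, a further rescaling by $|h|$ along a subsequence would give $h=-1$, $\dot y$ bounded and $y\to\infty$. By Lemma \ref{lem:flow} the pair would converge to a periodic Kepler motion. It would then have had an earlier collision, contrary to Lemma \ref{lem:min}. So the states lie in a compact set. Any limit gives a solution of zero energy with no binary collision at negative times.

Before rescaling, $y$ is concave on a fixed interval $[T-\delta,T]$, since there $\ddot y\leq-c/y^2+C<0$. For large $\Lambda$ its minimum on this interval is therefore at $T$. Hence the limit solution has $y(t)\geq y(0)$ for $t\leq0$, and exists for all negative time. Its backward orbit on the collision manifold cannot tend to $c^+$, as then $\rho\to0$. It cannot have $v\to-\infty$, as Lemma \ref{lem:horn} in reversed time would give a bound pair and infinitely many collisions. So it tends to $c^-$ and is a branch. Its first collision is $A$, so it is $\Gamma_A$.
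\end{proof}

\subsection{The Elastic Problem}
Replace one pair by a single point mass. This leaves $n-1$ point masses $M_1,\dots,M_{n-1}$, which we call \emph{rods}. Let them move freely and collide elastically. Consider a motion $Z(\tau)$, $\tau\geq0$, in which rods $i$ and $i+1$ start at the same point and separate with zero total momentum. The other rods start at rest, at distinct positions. The number of collisions in an elastic motion on the line is bounded, locally uniformly in the masses \cite{Gal,Sin,BFK}.

\begin{lemma}\label{lem:rods}
\begin{enumerate}[(i)]
\item For almost all initial positions, no two collisions occur at the same time.
\item At each collision of such a motion, the relative kinetic energy of the two rods is less than the total kinetic energy.
\item For masses in an open set of full measure, every such motion has strictly increasing final velocities.
\end{enumerate}
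\end{lemma}
\begin{proof}
(i) Fix a finite sequence of collisions and unfold the motion into a straight line. Its direction is fixed and is transverse to the hyperplane of initial positions. So it meets a given subspace of codimension two only for a null set of initial positions.

(ii) The sum $\sum M_kZ_k\dot Z_k$ vanishes at $\tau=0$ and is strictly increasing. If the two energies were equal, the centre of the two rods and all other rods would be at rest, and the sum would vanish again.

(iii) Put $\nu_k=M_kM_{k+1}/(M_k+M_{k+1})$ and $a_k=\sqrt{\nu_k}\,(\dot Z_{k+1}-\dot Z_k)$. A collision across gap $k$ acts by
\[
a_k\mapsto-a_k,\qquad a_{k-1}\mapsto a_{k-1}+\lambda_{k-1}a_k,\qquad a_{k+1}\mapsto a_{k+1}+\lambda_ka_k,
\]
where $\lambda_k=2\sqrt{\nu_k\nu_{k+1}}/M_{k+1}$. The map from masses to the $\lambda_k$ is a submersion, since $\lambda_k$ has positive derivative in $M_{k+2}$ and involves no later mass. Up to a common factor, the initial values are $a_i=1$, $a_{i-1}=-\lambda_{i-1}/2$, $a_{i+1}=-\lambda_i/2$, and zero otherwise. For a fixed sequence of collisions the $a_k$ are thus polynomials in the $\lambda$'s. Locally in the masses only finitely many sequences occur. It suffices to show that, for each of them, no final polynomial is identically zero.

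Count the start as a collision at $i$. Call an index \emph{fresh} if it has collided and neither neighbour has collided since. Call it \emph{pending} if a neighbour has collided and it has not collided since. Any other index has $a_k=0$, and only pending indices can collide. We claim that at every stage:
\begin{itemize}
\item if $k$ is pending, then $a_k\not\equiv0$ and its coefficients of top degree are at most zero;
\item if $k$ is fresh, then $a_k\not\equiv0$ and $\deg a_{k\pm1}>\deg a_k$.
\end{itemize}
This is true initially. When a pending index $k$ collides, it becomes fresh, and each neighbour $l$ becomes pending and receives a term $\lambda a_k$. If $l$ was fresh, this term has higher degree than $a_l$. Otherwise the signs prevent cancellation in top degree. In both cases the new $a_l$ has the required signs and has degree greater than $\deg a_k$. No degree decreases, so the claim persists.

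Finally, every index collides at some time, because a rod struck from one side only keeps moving towards its resting neighbour on the other side. So all final polynomials are non-zero.
\end{proof}

We can now specify the masses. Let $\MM_n$ be the set on which every triple of consecutive masses is non-degenerate and, for each choice of the merged pair and of $i$, the rod masses lie in the open set of Lemma \ref{lem:rods}(iii). It is open and has full measure.

\subsection{The Elastic Limit}
Consider a sequence of rescaled solutions with $\Lambda\to\infty$ and with a distinguished pair, the \emph{binary}, of energy $h$. Let $Q_1<\dots<Q_{n-1}$ be the positions of its centre of mass and of the other bodies, and let $D_k=Q_{k+1}-Q_k$. The sequence \emph{shadows} a motion $Z$ of the rods at a collision-free time $\tau$, with binary energy $h_*<0$, if
\[
Q(\Lambda\tau)/\Lambda\to Z(\tau),\qquad\dot Q(\Lambda\tau)\to\dot Z(\tau),\qquad h(\Lambda\tau)\to h_*.
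\]
Let $\Omega(h)=\mathrm{const}\cdot|h|^{3/2}$ be the frequency of collisions of an isolated binary.

\begin{lemma}\label{lem:shadow}
Suppose the sequence shadows $Z$ at some time, with binary energy $h_*$.
\begin{enumerate}[(i)]
\item It continues to do so until the next collision of $Z$. In an interval of length $\Delta\tau$ the binary collides $\Lambda(\Omega(h_*)\Delta\tau+o(1))$ times.
\item Suppose this collision involves only rods $k$ and $k+1$, which approach with relative speed $u$. For any large fixed $L$, the gap $D_k$ falls to $L$ with
\[
\dot D_k=-u+O(1/L)+o(1),\qquad h=h_*+O(1/L)+o(1).
\]
The internal energy of the two or three bodies concerned tends to the relative kinetic energy of the two rods, plus the limiting internal energy of the binary if it is one of them.
\item Suppose the internal states of these bodies at $D_k=L$ lie in a compact set of states that, in isolation, escape as the same two rods. If their escape speeds tend to $u'$, the sequence goes on to shadow the motion in which these rods separate with relative speed $u'$ and unchanged total momentum. The binary energy is determined by conservation of energy. For two single bodies this always applies, with $u'=u$.
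\item If $Z$ has strictly increasing velocities, the solutions disintegrate for large $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
While $h$ stays in a compact subset of $(-\infty,0)$ and all $D_k\geq L$, we have, as in \eqref{eq:far},
\[
|\ddot Q|\leq C\sum_kD_k^{-2},\qquad|\dot h|\leq C\sum_kD_k^{-3}.
\]
A gap of order $\Lambda$ contributes $O(1/\Lambda)$ to the integrals of the right sides over a time of order $\Lambda$. A gap that is at least $L$, and changes at a rate bounded away from zero, contributes $O(1/L)$. These bounds keep the velocities and $h$ close to their initial values, and so they persist by continuity. This proves the convergence in (i) and the estimates in (ii). It also proves (iv), where all gaps start at order $\Lambda$ and grow linearly. The count in (i) follows by applying Lemma \ref{lem:flow} to each period of the binary.

During an approach, the other velocities and the total momentum of the two rods change by $o(1)$. So does $h$ if the binary is not involved. Conservation of the total energy then gives the last statement of (ii).

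For (iii), pass to a subsequence on which the internal states converge. The external field tends to zero. By Lemma \ref{lem:flow}, the solutions therefore converge to the isolated one until $D_k$ has grown to any given $L'$. At that point $\dot D_k=u'+O(1/L')+o(1)$. By the bounds above, the later changes are also $O(1/L')+o(1)$. Let $L'\to\infty$.
\end{proof}

The lemma applies to arbitrary sequences, so its conclusions hold uniformly on the arcs used below. The passages in (ii) and (iii) add only $o(\Lambda)$ to the number of collisions of the binary.

\subsection{Gluing Together}
Let the masses belong to $\MM_n$. Let $\UU\subset\PP$ be an open set containing a point whose solution ends, at time $T$, in a multiple collision involving triple $j$. Choose a pair produced by this triple, and call it the binary.

Apply Lemma \ref{lem:launch} with a branch that produces the binary. We may take $b_0$ so close to $q^*$ that $x(\Lambda)\in\UU$ for all large $\Lambda$. Let $Z$ be the elastic motion that starts from $b_0$, with the escape velocities of the branch and the other rods at rest. By Lemma \ref{lem:rods} we may assume that its collisions occur one at a time, and its final velocities are then strictly increasing. Let $h_0<0$ be the limiting binary energy on the branch. The proof of Lemma \ref{lem:shadow}(iii) shows that the solutions of $x(\Lambda)$ shadow $Z$ for small $\tau>0$, with binary energy $h_0$.

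A collision of $Z$ involving the binary is an \emph{encounter}. Let $0<\tau_1<\tau_2<\dots$ be the finitely many encounter times. An encounter is \emph{good} if its three bodies form a triple that produces the binary.

\begin{proposition}\label{prop:glue}
\begin{enumerate}[(i)]
\item If all encounters are good, then $\UU$ contains solutions that disintegrate, with arbitrarily large limiting speeds.
\item If there is an $r$-th encounter and all earlier ones are good, then $\UU$ contains solutions that end in a triple collision of the three bodies of that encounter. These collisions occur arbitrarily close to time $T$, and after arbitrarily many binary collisions.
\end{enumerate}
\end{proposition}
\begin{proof}
If there is no encounter, (i) follows from Lemma \ref{lem:shadow}. At an encounter, use the notation of Section \ref{sec:three}, reflecting the line if necessary so that the binary is $A$. Let $u$ be the speed of approach. The branch has zero energy, so the total kinetic energy of the rods is $-\mu_1h_0$. Lemma \ref{lem:rods}(ii) gives
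\begin{equation}\label{eq:neg}
e_0=\tfrac12\mu u^2+\mu_1h_0<0.
\end{equation}
For a large fixed $L$, the set
\[
\Sigma=\{y=L,\ -2u\leq\dot y\leq-u/2,\ 2h_0\leq h\leq h_0/2,\ e\leq e_0/2\}
\]
is compact and satisfies the hypotheses of Proposition \ref{prop:scatter}. Solutions that shadow $Z$ up to the encounter arrive at $\Sigma$ transversally, by Lemma \ref{lem:shadow}(ii). An arc of such solutions therefore gives an arc in $\Sigma$. The number of collisions of the binary since time $0$ is a counter on it. At the $r$-th encounter this counter is
\begin{equation}\label{eq:count}
\ell=\Lambda\bigl(\Omega(h_0)\tau_r+o(1)\bigr).
\end{equation}

We prove the following statement by induction on $r$, as long as the encounters before the $r$-th are good.

\smallskip\noindent
$(S_r)$ \emph{There is a sequence of subarcs of the curve $x(\Lambda)$, with $\Lambda\to\infty$, whose solutions shadow $Z$ uniformly up to $\tau_r$ with binary energy $h_0$, and whose numbers of turns at the $r$-th encounter tend to infinity.}
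\smallskip

For $(S_1)$, take the arcs $\nu\leq\Lambda\leq2\nu$ with $\nu\to\infty$ and use \eqref{eq:count}.

Assume $(S_r)$, and suppose the $r$-th encounter is good. Shorten the arcs so that they make exactly $k_0$ turns. By \eqref{eq:count}, $\Lambda$ is then constant on each arc up to a factor $1+o(1)$. Fix a small $\delta>0$. Proposition \ref{prop:scatter}(i) gives subarcs in a fixed compact set $\mathcal G$, on which the escape speed $u'$ of the isolated triple has range $[u-\delta,u+\delta]$. By Lemma \ref{lem:shadow}(iii), the solutions go on to shadow the motions in which the two rods separate with speed $u'$. The binary energy becomes
\[
h(u')=\mu_1^{-1}\bigl(e_0-\tfrac12\mu u'^2\bigr).
\]
For small $\delta$ these motions have the same sequence of collisions as $Z$. For $u'=u$ the motion is $Z$ itself.

Suppose there is a further encounter. Its time $\tau_{r+1}(u')$ is a rational function of $u'$, and the counter there is
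\[
\Lambda\bigl(\Omega(h_0)\tau_r+\Theta(u')+o(1)\bigr),\qquad\Theta(u')=\Omega(h(u'))\,\bigl(\tau_{r+1}(u')-\tau_r\bigr).
\]
The function $\Theta$ is not constant on any interval. If it were, $(\frac12\mu u'^2-e_0)^3$ would be the square of a rational function, whereas by \eqref{eq:neg} it has two distinct roots of order three. So, for fixed $\delta$, the number of turns tends to infinity. Letting $\delta$ tend to zero slowly along the sequence gives $(S_{r+1})$.

If instead the $r$-th encounter is the last, letting $\delta\to0$ gives solutions that shadow $Z$ beyond its last collision. They disintegrate by Lemma \ref{lem:shadow}(iv). In the original units their speeds are of order $\sqrt\Lambda$. This proves (i).

For (ii), take the arcs of $(S_r)$ and follow the $n$-body solutions on from $\Sigma$. Until a $B$-collision we have $\ddot y\leq o(1)$, and the other bodies remain far apart. So within a bounded rescaled time each solution has a $B$-collision or a triple collision of the three bodies. Suppose that on some arc the $B$-collision always comes first. Then, by Lemma \ref{lem:flow}, the total number of $A$-collisions before it is constant on the arc.

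Apply Proposition \ref{prop:scatter}(ii) to two subarcs of $k_0$ turns, on which the counter is near its least and its greatest value. This gives two points of the arc in $\mathcal K$ whose counters differ by an amount tending to infinity along the sequence. By Lemma \ref{lem:flow} and the compactness of $\mathcal K$, their solutions have a bounded number of $A$-collisions between $\Sigma$ and the $B$-collision. For large $\Lambda$ the two totals therefore differ, a contradiction. So a triple collision occurs on the arc. In the original units its time is $T+O(\Lambda^{-1/2})$, and by \eqref{eq:count} it is preceded by at least $c\Lambda$ binary collisions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (ii), let $\UU$ be a neighbourhood of the initial condition, and let triple $j$ take part in the collision. It produces pair $j$ or pair $j+1$. After a reflection we may assume that it produces pair $j+1$, and we take this as the binary. Every encounter involves triple $j$ or triple $j+1$. If all are good, Proposition \ref{prop:glue}(i) applies.

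Otherwise the first encounter that is not good involves triple $j+1$, and Proposition \ref{prop:glue}(ii) gives a collision of this triple within $\UU$. This triple does not produce pair $j+1$, so it produces pair $j+2$. Repeat the argument with $j+1$ in place of $j$. The process stops at the latest with pair $n-1$, which belongs to only one triple. This proves (ii).

For (i), the set $\{T^+\leq T\}$ is closed. If it had interior, Proposition \ref{prop:squeeze} would give an interior point leading to a multiple collision. By (ii) there would be points arbitrarily close to it with $T^+=\infty$, which is absurd. So the set is nowhere dense. Time reversal and Baire's theorem complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Proposition \ref{prop:branches} there is an $\eta$ for which $(1,\eta,1)$ and $(\eta,1,\eta)$ are both non-degenerate. By reflection symmetry, each of these triples produces both of its pairs. Consider the non-empty open set of masses in $\MM_n$ with $(m_1,\dots,m_4)$ close to $(1,\eta,1,\eta)$. For these, triples $1$ and $2$ both produce pair $2$.

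Start from any multiple collision involving one of these triples, for instance the homothetic total collapse, and let $T$ be its time. Take pair $2$ as the binary. It has a neighbour on each side and recoils towards one that is at rest, so there is a first encounter. Proposition \ref{prop:glue}(ii) with $r=1$ gives a nearby solution that ends in a collision of triple $1$ or $2$. It does so at nearly the same time, and after as many binary collisions as we please.

By iteration and Lemma \ref{lem:flow}, we obtain nested closed balls $\Ball_k\subset\PP$ such that every solution from $\Ball_k$ has at least $k$ binary collisions before time $T+1$. A point of their intersection has infinitely many, so $T^+\leq T+1$. By Lemma \ref{lem:isolated} its solution does not end in a multiple collision. By Corollary \ref{cor:zeipel} it has a non-collision singularity.
\end{proof}

\section{Concluding Remarks}
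For almost all masses, regularising the binary collisions of the collinear $n$-body problem is enough to make a generic solution global. The regularisation also cannot be taken further. The solutions constructed near a multiple collision at time $T$ are arbitrarily large at time $T+1$, so no multiple collision orbit has a continuation that is continuous in the initial condition.

Two questions are left open. The first is whether the singular set has measure zero. Theorem \ref{thm:main} concerns category only, and its proof selects a small set of phases at each encounter without estimating the probability of the others.

The second concerns the excluded masses, which are of two kinds. Some give equal final velocities in the elastic problem, as equal masses do for large $n$. This leaves groups of bodies whose slower motion would need a separate analysis. The others have a degenerate triple. If both branches converge to $c^+$, a near triple collision need not create a tight binary at all, and a different argument is required.

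\end{document}
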